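# The Strong Set Disjointness Conjecture fails at every intermediate query time

Claude

*Autonomous unpublished manuscript*

## Abstract

A family of sets of total size $N$ can be stored in space $O(N^2/T^2)$ so that the disjointness of any two sets can be tested in time $O(T)$, for $T\le\sqrt N$. The Strong Set Disjointness Conjecture says that this is optimal up to logarithmic factors. We improve the bound by a polynomial factor at $T=N^\tau$ for **every** fixed $0<\tau<1/2$. Recent results on thin matrix products yield such an improvement only for $\tau<0.08$. We also improve the $n^2/T^2$ tradeoff for range mode queries, which dates from 2003, by a polynomial factor over the same range. The main tool is function inversion, applied to many small functions that can be evaluated from the input itself.

## 1. Introduction

In *set disjointness* we preprocess a family of sets of total size $N$. A query names two sets and asks whether they intersect. All our data structures also return a common element when there is one.

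### Previous results

**Set disjointness.** Tabulate the answers for all pairs of sets larger than $T$, and otherwise scan the smaller set. This takes space $O(N+N^2/T^2)$ and query time $O(T)$; see Cohen and Porat [CP10]. Goldstein, Kopelowitz, Lewenstein and Porat [GKLP17] proposed the following.

> **Strong Set Disjointness Conjecture.** Query time $T$ requires space $\tilde\Omega(N^2/T^2)$.

It is a standard basis for conditional space lower bounds and remains in use [GLP19, Bid26].

Alman and Vassilevska Williams [AV26] recently gave a data structure for the entries of a product of an $m\times D$ and a $D\times m$ matrix with $D\le m^{0.12}$. For every $q>0$ there is a $\gamma>0$ such that it has size $O(m^2/D^\gamma)$ and query time $O(D^q)$. Majdoddin [Maj26] extended this to $D\le m^{0.172}$.

Sets of size about $T$ can be hashed into a universe of size $D\approx T^2$, and there are $m\approx N/T$ of them. So these results already contradict the literal conjecture when $T\le N^{0.079}$. This route cannot reach $T=N^{1/3}$ with any dense representation of the factors, because they then have $mT^2\ge m^2$ entries. I know of no previous polynomial improvement for any $T\ge N^{0.08}$.

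**Range mode.** Here we preprocess an array of $n$ colors, and a query asks for a most frequent color in a subarray. Krizanc, Morin and Smid [KMS03] obtained space $O(n^2/T^2)$ and query time $O(T\log n)$ for $T\le\sqrt n$. To my knowledge, all later improvements, such as [CDLMW14], are by logarithmic factors.

### New results

**Theorem 1.** Let $T,G$ be positive integers with $G^5\le T$ and $G^{142}\le N/T^2$. Set disjointness on any family of total size at most $N$ has a data structure with space $\tilde O(N^2/(T^2G))$ and query time $\tilde O(T)$.

Thus, for every $0<\tau<1/2$, query time $\tilde O(N^\tau)$ is possible in space
$$\tilde O\big(N^{2-2\tau-\varepsilon}\big),\qquad \varepsilon=\min\Big\{\frac{\tau}{5},\ \frac{1-2\tau}{142}\Big\}>0 .$$

When no element lies in too many sets, the gain is much larger and extends to near-linear space.

**Theorem 2.** Suppose the family has total size at most $N$ and each element lies in at most $\Delta\ge1$ sets. Let $T,G$ be positive integers with $G^2\le\min\{T,\,N/(T\Delta)\}$. Then space $\tilde O(N+N^2/(T^2G))$ suffices for query time $\tilde O(T)$. In particular, space $\tilde O(N)$ suffices for query time $\tilde O(N^{2/5}+(N\Delta)^{1/3})$.

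**Theorem 3.** Let $T,g$ be positive integers with $g^{200}\le T$ and $g^{5300}\le n/T^2$. Range mode on an array of length $n$ has a data structure with space $\tilde O(n^2/(T^2g))$ and query time $\tilde O(T)$.

The constants are not optimized. The two endpoints of the curve are not settled here. We do not improve the space for constant query time, or the $\sqrt N$ query time for *arbitrary* families in near-linear space.

**Model.** We use a word RAM with $\Theta(\log N)$-bit words and measure space in words. The notation $\tilde O$ hides polylogarithmic factors in the input size. Dictionaries are sorted arrays. Queries are deterministic and always correct, and their time bounds are worst case. Preprocessing makes random choices whose required properties can be checked by brute force, so it runs in expected polynomial time.

### Ideas and credit

The starting point is the gapped string index of Bille et al. [BGLPRS24]. They phrase a query as an intersection question about dyadic pieces of the input. They then replace the table of answers by an inverter for a cheaply computable function, using 3SUM-Indexing [GGHPV20, KP19] and hence the Fiat–Naor scheme [FN99]. Applied directly to set disjointness, their structure takes space $\tilde O(N^2/T^{1/3})$, far more than the classical solution.

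We invert different functions. If each element lies in few sets, then a random group $J$ of $b$ sets is almost pairwise disjoint. For any set $A$, the rule
$$x\longmapsto\text{the member of }J\text{ containing }x$$
is then essentially a partial function from $A$ to $J$. It can be evaluated without any storage specific to the pair $(A,J)$, and its image consists of the members of $J$ that meet $A$. The classical table spends $b$ entries on this image. An inverter needs polynomially fewer, and is still faster than scanning $A$.

The remaining elements lie in many sets, so they form a universe only slightly larger than $T$. For them we use the construction of [AV26], with one further observation: the values it stores can be *summed* over slices of the universe. This removes the thinness requirement as far as space is concerned.

The inverter in Section 2 is a variant of known ones. The chains are due to Hellman [Hel80] and Fiat and Naor [FN99]. Listing bounded fibers appears in [BBM26, KKMV26, DGYZ26]. Finding heavy images by sampling at query time is from [GGPS23], and applying this to many small functions is from [DG26]. We prove the versions we need, so the paper is self-contained.

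## 2. Inverting many small functions

Let $\mathcal F$ be a family of maps $f:[s]\to[b]\cup\{\bot\}$, and let $K,t$ be positive integers. Assume that $|\mathcal F|,s,b,K,t$ are all $N^{O(1)}$. A *fiber* is a set $f^{-1}(y)$ with $y\in[b]$.

**Lemma 4.** Suppose every fiber has size at most $K$. There are a shared table of $\tilde O(Kt(s+Kb))$ words, and advice of $\tilde O(b/t)$ words for each $f\in\mathcal F$, such that any fiber can be listed using
$$\tilde O\big(K^2t^2(s/b+K)\big)$$
time and evaluations of $f$.

*Proof.* Put $\ell=2Kt$. If $b<8\ell^2$, evaluate $f$ everywhere, which is within the bound. Otherwise put
$$w=\lceil s/(2Kb)\rceil,\qquad c=\lfloor b/(8\ell^2)\rfloor\ge b/(16\ell^2).$$
Pad the domain with points mapped to $\bot$ so that $s=2Kbw$.

*One trial.* For each $y\in[b]$, draw a sequence of $w$ uniform points of $[s]$ and a uniform fallback value in $[b]$. Also draw $c$ uniform starting values in $[b]$. All draws are independent, and they go in the shared table.

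Fix $f$. A *step* from $y$ *selects* the first point $z$ in the sequence of $y$ with $f(z)\ne\bot$, and moves to $f(z)$. If there is no such point, it moves to the fallback value. Steps from different values are independent, and they satisfy two estimates.

1. A step moves to any given value with probability at most $wK/s+1/b\le2/b$.
2. A step selects any given $z$ with $f(z)\neq\bot$ with probability at least $(w/s)(1-Kb/s)^{w}\ge1/(4Kb)$.

A *chain* consists of a starting value and the next $\ell-1$ values reached by steps. The advice stores the $c$ pairs (endpoint, start).

On query $y$, walk from $y$ for at most $\ell-1$ steps, stopping at the first stored endpoint (possibly $y$ itself). If one is found, replay one chain with that endpoint and report every selected point that maps to $y$. This takes $O(\ell w)$ evaluations and $\tilde O(\ell w)$ time.

*Success probability.* Fix $z$ with $f(z)=y$. For $k\in[c]$ and $a\in[\ell-1]$, let $E_{k,a}$ be the event that:

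- chain $k$ has $\ell$ distinct values;
- its $a$-th step selects $z$;
- it shares no value with another chain.

On this event, the walk from $y$ follows chain $k$ to its endpoint, and the query reports $z$. The events $E_{k,a}$ are pairwise disjoint, because each specifies the unique place where $y$ occurs among all chains.

Reveal chain $k$ one value at a time, and then the other chains. We require that the first $a$ values be distinct and different from $y$, and that the next step select $z$. We further require that the later values of chain $k$ be new, and that all values of the other chains avoid chain $k$.

Given the earlier requirements, the selection uses a fresh step, so it has probability at least $1/(4Kb)$. Each of the fewer than $c\ell$ other requirements forbids at most $\ell$ values. A start or a fresh step violates such a requirement with conditional probability at most $2\ell/b$. A repeated step cannot violate it, since it leaves a value outside chain $k$ and has already been seen to lead outside chain $k$. Hence
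$$\Pr[E_{k,a}]\ge\frac{1-2c\ell^2/b}{4Kb}\ge\frac1{8Kb}.$$
One trial therefore reports $z$ with probability at least $c(\ell-1)/(8Kb)\ge1/(256K\ell)$.

*Repetition.* Use $O(K\ell\log N)$ independent trials. By a union bound, with high probability every pair $(f,z)$ with $f(z)\ne\bot$ succeeds in some trial. The advice per map is $\tilde O(K\ell c)=\tilde O(b/t)$. The shared table has size $\tilde O(K\ell bw)$, and a query costs $\tilde O(K\ell^2w)$. Substituting $\ell$ and $w$ gives the stated bounds. ∎

**Lemma 5.** With no assumption on fiber sizes, the same space suffices to find a preimage of $y$, or report that none exists, using
$$\tilde O\big(s/K+K^2t^2(s/b+K)\big)$$
time and evaluations.

*Proof.* Sample the points of $[s]$ at rate $\min\{1,C\log N/K\}$, for a large constant $C$. With high probability, the sample $Z$ has size $\tilde O(1+s/K)$ and meets every fiber larger than $K$ of every $f\in\mathcal F$. Put $Z$ in the shared table.

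Let $f'$ be $f$ with all values in $f(Z)$ replaced by $\bot$. Its fibers have size at most $K$, so Lemma 4 applies to the maps $f'$.

A query first computes $f(Z)$. If $y\in f(Z)$, it has found a preimage. Otherwise $f^{-1}(y)=f'^{-1}(y)$, and each evaluation of $f'$ now costs one evaluation of $f$ and one lookup. ∎

## 3. Elements in few sets: proof of Theorem 2

Store all sets in sorted order. Let $(A,B)$ be a query with $|A|\le|B|$. If $|A|\le T$, scan $A$. Otherwise let $\sigma\ge2$ be the power of two with $\sigma T/2<|A|\le\sigma T$.

We build one structure for each of the $O(\log N)$ values of $\sigma$. Both $A$ and $B$ belong to the family $\mathcal S_\sigma$ of sets larger than $\sigma T/2$, which has at most $m:=2N/(\sigma T)$ members.

If $\sigma^2\ge G$, tabulate all answers for $\mathcal S_\sigma$. This takes $O(m^2)=O(N^2/(T^2G))$ words.

Suppose instead that $\sigma^2<G$. Put
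$$K=\sigma,\qquad t=\lceil G/\sigma^2\rceil,\qquad b=\lceil G^2/\sigma\rceil .$$
Then
$$b\le 2G^2/\sigma\le m/\Delta,\qquad K^3t^2\le4G^2/\sigma\le4b. \tag{1}$$

**Groups.** Pad $\mathcal S_\sigma$ with empty sets until it has $b\lceil m/b\rceil\le2m$ members. Partition it uniformly at random into groups of size $b$. By (1), a given element lies in at least $\lambda$ sets of a given group with probability at most
$$\frac{\Delta^\lambda}{\lambda!}\Big(\frac bm\Big)^\lambda\le\frac1{\lambda!}.$$
So for some $\lambda=O(\log N)$ we may fix a partition in which no element lies in more than $\lambda$ sets of any group.

For each element $x$ and group $J$, store the list of members of $J$ containing $x$, omitting empty lists. These lists have total size at most $N$.

**Functions.** For each $A\in\mathcal S_\sigma$ with $|A|\le\sigma T$, and each group $J$, define
$$f_{A,J}:[\sigma T]\times[\lambda]\to[b]\cup\{\bot\}.$$
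Its value at $(p,e)$ is the index in $J$ of the $e$-th member of $J$ containing the $p$-th element of $A$. The value is $\bot$ if that element or that member does not exist. The stored lists evaluate this map in $\tilde O(1)$ time.

A set $B\in J$ meets $A$ exactly when its index has a preimage, and any preimage identifies a common element. Apply Lemma 5 to all these maps, with $s=\lambda\sigma T$.

**Time.** By (1), the query time is
$$\tilde O\big(s/K+K^2t^2s/b+K^3t^2\big)=\tilde O(s/K+G^2)=\tilde O(T).$$

**Space.** There are $O(m^2/b)$ maps, so their advice occupies
$$\tilde O(m^2/t)=\tilde O\big(N^2/(T^2G)\big)$$
words. The shared table has size $\tilde O(Kt(s+Kb))=\tilde O(GT)$, and $GT\le N$. This proves the first assertion.

For the second, take $T=\lceil N^{2/5}+(N\Delta)^{1/3}\rceil$. If $T>\sqrt N$, use the classical structure. Otherwise take $G=\lfloor N/T^2\rfloor$. The hypotheses follow from $T^5\ge N^2$ and $T^3\ge N\Delta$, and the space is $\tilde O(N)$. ∎

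## 4. Inner products of arbitrary length

The identity used below is Schönhage's [Sch81]. Using its tensor powers to answer entry queries from a few stored values and a few products is due to [AV26], building on [Cop82]. Our addition is the sum over slices in (4).

**Lemma 6.** Let $G=3^r$ with $r\ge1$, and let $m\ge G^{145}$. Let $X,Y$ be $m\times u$ integer matrices, where $m$, $u$ and the absolute values of the entries are $N^{O(1)}$. There is a data structure of size
$$\tilde O\big(m^2/G+muG^{139}+mG^{145}\big)$$
that returns any entry of $XY^{\mathsf T}$ in time $\tilde O(u/G^2+G^5)$.

*Proof.* Put $h=5r$, $L=140r$ and $D=4^h=1024^r\ge G^6$.

**The identity.** Call the letters $1,2,3$ *outer* and the letters $4,5,6,7$ *inner*. For $x,y\in\mathbb Z^7$, set
$$p=\begin{pmatrix}x_4&x_5&0\\x_6&x_7&0\\-x_4-x_6&-x_5-x_7&0\end{pmatrix},\qquad
q=\begin{pmatrix}y_4&y_5&-y_4-y_5\\y_6&y_7&-y_6-y_7\\0&0&0\end{pmatrix}.$$
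Define the bilinear forms
$$P_{ij}=(x_i+p_{ij})(y_j+q_{ij})\qquad(i,j\in[3]),$$
$$P_*=-(x_1+x_2+x_3)(y_1+y_2+y_3),\qquad P_\circ=\sum_{a=4}^7x_ay_a .$$
The columns of $p$ and the rows of $q$ sum to zero, and $\sum_{i,j}p_{ij}q_{ij}=P_\circ$. Therefore
$$P_\circ=P_*+\sum_{i,j\in[3]}P_{ij}. \tag{2}$$

For a word $w$ of length $L$ over $[3]^2\cup\{*,\circ\}$, let $P_w=P_{w_1}\otimes\dots\otimes P_{w_L}$. This is a bilinear form on vectors indexed by $[7]^L$. If $w$ contains no $\circ$, every factor has rank one, so $P_w(x,y)=\varphi_w(x)\psi_w(y)$ for integer linear forms $\varphi_w,\psi_w$.

Let $Q\subseteq[L]$ have size $h$, let $i,j\in[3]^{L-h}$, and let $\kappa\in\{4,5,6,7\}^h$. Write $\langle Q,i,\kappa\rangle$ for the word that spells $\kappa$ on $Q$ and $i$ off $Q$. Write $w(Q,i,j)$ for the word with $\circ$ on $Q$ and the successive pairs $(i_a,j_a)$ off $Q$.

If $x$ and $y$ are supported on words with exactly $h$ inner letters, then
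$$P_{w(Q,i,j)}(x,y)=\sum_\kappa x_{\langle Q,i,\kappa\rangle}\,y_{\langle Q,j,\kappa\rangle}. \tag{3}$$
Indeed, the factors $P_\circ$ force both index words to carry the same inner letters on $Q$. All their other letters must then be outer. On outer letters, $P_{ij}$ is just $x_iy_j$.

**Packing the matrices.** Put
$$\rho=\Big\lfloor\sqrt{\tbinom Lh}\Big\rfloor,\qquad \nu=\rho\,3^{L-h},\qquad M_e=\tbinom Le\,9^{L-e}.$$
Then $M_h\le4\nu^2$. Also $\binom Lh\le(28\mathrm e)^{5r}\le81^{5r}=G^{20}$, so $\nu\le G^{145}\le m$. Choose distinct $h$-subsets $Q_{\alpha\beta}\subseteq[L]$ for $\alpha,\beta\in[\rho]$.

After padding with zeros, split the rows into $O(m/\nu)$ *bands* of $\nu$ rows, and the columns into $\lceil u/D\rceil$ *slices* of $D$ columns. Index the rows of a band by $(\alpha,i)\in[\rho]\times[3]^{L-h}$, and the columns of a slice by $\kappa$.

For bands $I,J$ and a slice $k$, define vectors $x^{I,k}$ and $y^{J,k}$ by
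$$x^{I,k}_{\langle Q_{\alpha\beta},i,\kappa\rangle}=X[(I,\alpha,i),(k,\kappa)],\qquad
y^{J,k}_{\langle Q_{\alpha\beta},j,\kappa\rangle}=Y[(J,\beta,j),(k,\kappa)],$$
with all other coordinates zero. Define
$$V_{IJ}(w)=\sum_kP_w\big(x^{I,k},y^{J,k}\big). \tag{4}$$
By (3), the entry of $XY^{\mathsf T}$ in row $(I,\alpha,i)$ and column $(J,\beta,j)$ equals $V_{IJ}(w(Q_{\alpha\beta},i,j))$.

**What is stored.** Call the letters $*$ and $\circ$ *special*. We store two kinds of values.

- **(a)** We store $V_{IJ}(w)$ for all $I,J$ and all $w$ that have exactly $h-r$ special letters, with every $*$ preceding every $\circ$.
- **(b)** We store $\varphi_w(x^{I,k})$ and $\psi_w(y^{I,k})$ for all $I,k$ and all $w$ with no $\circ$ and at most $h$ stars.

For $1\le e\le h$,
$$\frac{M_{e-1}}{M_e}=\frac{9e}{L-e+1}\le\frac{9h}{L-h}=\frac13 .$$
So there are at most $(h+1)M_{h-r}\le(h+1)M_h/G$ words of kind (a), and their values occupy $\tilde O(m^2/G)$ space in total. This term does not depend on the number of slices.

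There are at most $2M_h$ words of kind (b). Their values occupy
$$O\big((m/\nu)(u/D+1)\nu^2\big)=O\big(muG^{139}+mG^{145}\big)$$
space. Since $L=O(\log N)$, all keys and values have $O(\log N)$ bits.

**The query.** By (2) and linearity, $V_{IJ}(w)$ is the sum of the ten values obtained by replacing one chosen $\circ$ in $w$ by $*$ or by a pair in $[3]^2$.

Start from the query word, which has $h$ circles and no stars, and recursively expand the leftmost circle. Stop as soon as $r$ circles have been replaced by pairs, or no circle remains.

In the first case the word is of kind (a), and we look up its value. Otherwise it is of kind (b), and we compute (4) as a sum of $\lceil u/D\rceil$ products of stored numbers.

A terminal word is determined by which circles were replaced by pairs, and by those pairs. So the number of terminal words is at most
$$\sum_{a\le r}\binom ha9^a\le36^r\Big(1+\frac9{36}\Big)^{5r}\le110^r .$$
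Since $9\cdot110\le1024$ and $110\le3^5$, the query time is $\tilde O(110^r\lceil u/D\rceil)=\tilde O(u/G^2+G^5)$. ∎

## 5. Proof of Theorem 1

If $G<3$, use the classical structure. Otherwise round $G$ down to a power of three. Note that $N\le N^2/(T^2G)$.

Put $\Delta=N/(TG^2)\ge1$. Call an element *frequent* if it lies in more than $\Delta$ sets. We search separately for infrequent and frequent common elements. Theorem 2 handles the restriction of the family to infrequent elements within the required bounds.

Now restrict the family to frequent elements. There are at most $u:=TG^2$ of them, and we number them from $1$. A query involving a restricted set of size at most $T$ is answered by scanning. At most $m:=\lceil N/T\rceil$ sets remain, and we pad their number to $m$.

We find witnesses by standard isolation. For each $e\in\{1,\dots,\lceil\log_2u\rceil+1\}$, draw $O(\log N)$ subsets $U\subseteq[u]$ at rate $2^{-e}$. If $|A\cap B|=k\ge1$, one of these rates $\pi$ satisfies $1/4<k\pi\le1/2$. At that rate,
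$$\Pr\big[\,|A\cap B\cap U|=1\,\big]\ge k\pi(1-k\pi)\ge1/8 .$$
So we may fix the samples such that every intersecting pair has some $U$ with $|A\cap B\cap U|=1$.

For each $U$, apply Lemma 6 to the matrices
$$X[A,x]=x\cdot\mathbf 1[x\in A\cap U],\qquad Y[B,x]=\mathbf 1[x\in B].$$
The lemma applies because $m\ge N/T\ge TG^{142}\ge G^{147}$.

A query computes the entry $(A,B)$ for each $U$ and tests whether that number belongs to both sets. It finds a common element whenever one exists. Its time is $\tilde O(u/G^2+G^5)=\tilde O(T)$. The space is
$$\tilde O\Big(\frac{N^2}{T^2G}+NG^{141}+\frac{NG^{145}}T\Big)=\tilde O\Big(\frac{N^2}{T^2G}\Big),$$
by the two hypotheses on $G$. ∎

**Corollary 7.** Let $N,T,G$ be as in Theorem 1.

1. For fixed $k\ge2$, whether $k$ query sets have a common element can be decided in time $\tilde O(T)$ and space $\tilde O((N/T)^k/G)$. This improves the $O((N/T)^k)$ bound of [GKLP17].
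2. Documents of total length $N$ can be indexed in space $\tilde O(N^2/(T^2G))$ so that, given patterns $P_1,P_2$, we can find a document containing both, or report that none exists, in time $\tilde O(|P_1|+|P_2|+T)$.

*Proof.* (1) If some query set has size at most $T$, scan it. For each of the at most $(N/T)^{k-2}$ tuples of $k-2$ larger sets, apply Theorem 1 to the family restricted to their intersection.

(2) As in [BGLPRS24], cover the suffix array of the collection by dyadic intervals. Associate with each interval the set of documents having a suffix in it. These sets have total size $O(N\log N)$. Each pattern corresponds to $O(\log N)$ dyadic intervals, so $O(\log^2N)$ queries to the structure of Theorem 1 suffice. ∎

## 6. Range mode: proof of Theorem 3

Store the sorted positions of each color. The frequency of any color in any interval can then be computed in $O(\log n)$ time. It therefore suffices to produce $\tilde O(T)$ *candidates* that include a mode.

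Put $k=g^4$ and $b=k^2=g^8$. Divide the array into *blocks* of length $T$, and *superblocks* of $k$ blocks. Since $kT\le n$, padding to a whole number of superblocks at most doubles the length. Let $m=\Theta(n/T)$ be the number of blocks. Our space budget is $\tilde O(m^2/g)$, which absorbs $\tilde O(n)$.

A query interval consists of a possibly empty run of whole blocks $i,\dots,j$, and at most $2T$ other entries. As in [KMS03], these entries together with any one mode of the whole blocks include a mode of the interval. So we only need a mode of blocks $i,\dots,j$. Write $F_{ij}(x)$ for the frequency of color $x$ in these blocks.

If $i$ and $j$ lie in the same superblock, we look up the answer in a table of total size $mk=O(n)$. From now on they lie in superblocks $I<J$.

### 6.1 Reduction to medium colors

In a given superblock, call a color *rare* if it occurs at most $g^3$ times (possibly zero), *common* if it occurs more than $k$ times, and *medium* otherwise.

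A superblock has at most $T$ common colors. We store them and take those of $I$ and $J$ as candidates.

Fix $i$ and $J$, and let $j$ range over the blocks of $J$. The maximum of $F_{ij}$ over the colors rare in $J$ is nondecreasing in $j$, and it grows by at most $g^3$ in total. Store a maximizer at the first block and at each block where the maximum grows. The last color stored at or before $j$ is still a maximizer at $j$, and we take it as a candidate. The total space is $O(m\cdot(m/k)\cdot g^3)=O(m^2/g)$. Colors rare in $I$ are handled symmetrically.

Let $C_I$ be the sorted list of medium colors of $I$, so $|C_I|\le gT$. We store these lists. It remains to maximize $F_{ij}$ over $C_I\cap C_J$, which we may assume is nonempty.

Let $F^\circ(x)$ count the occurrences of $x$ strictly between superblocks $I$ and $J$. For $x\in C_I\cap C_J$,
$$F^\circ(x)\le F_{ij}(x)\le F^\circ(x)+2k. \tag{5}$$
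For each pair $(I,J)$, store $\mu=\max_{x\in C_I\cap C_J}F^\circ(x)$. Call $x\in C_I\cap C_J$ *live* if $F^\circ(x)\ge\mu-2k$. By (5), every maximizer is live. Liveness can be tested in $O(\log n)$ time.

We distinguish two cases and store which one applies to each pair $(I,J)$.

### 6.2 At most $T/b$ live colors

Identify the $b$ block pairs $y=(i,j)$ of $(I,J)$ with $[b]$. For each $y$, rank the live colors by $F_y$, breaking ties by name.

By random sampling, fix one set $Z\subseteq[gT]$ of size $\tilde O(T)$ with the following property. For all $I,J,y$ with at least $g$ live colors, $Z$ contains the position in $C_I$ of one of the top $g$ live colors. Call the colors at these positions $Z$ of $C_I$ *sampled*, and take them as candidates.

Say that a live color *survives for* $y$ if it ranks strictly above every sampled live color. At most $g$ colors survive for each $y$. The top color for $y$ is either sampled or survives for $y$.

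There are at most $gb$ survivals in total, so at most $b/g$ colors survive for more than $g^2$ values of $y$. Store these colors for $(I,J)$ and take them as candidates.

Define
$$f_{IJ}:[gT]\times[g^2]\to[b]\cup\{\bot\}$$
by letting $f_{IJ}(p,e)$ be the $e$-th value $y$ for which the $p$-th color of $C_I$ survives, or $\bot$ if there is none. Its fibers have size at most $g$. If the top color for $y$ is not already a candidate, its position appears in $f_{IJ}^{-1}(y)$. So it suffices to list this fiber.

Apply Lemma 4 with $s=g^3T$ and $K=t=g$. The space per pair $(I,J)$ is $\tilde O(b/g)$, for a total of $\tilde O(m^2/g)$. The shared table has size $\tilde O(g^5T)=\tilde O(n)$. A query uses $\tilde O(T/g+g^5)=\tilde O(T)$ evaluations.

We now bound the cost of these evaluations. The query first processes the sampled colors, to find the best sampled live color for each of the $b$ values of $y$. After that, evaluating $f_{IJ}$ at a color that is not live takes $O(\log n)$ time. The first time a live color is met, we compute its survival list in $\tilde O(b)$ time and cache it. There are at most $T/b$ live colors, so the total time, including the processing of the sample, is $\tilde O(T+b)=\tilde O(T)$.

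### 6.3 More than $T/b$ live colors

Here we subtract the counts of a reference color, as in Fredman's trick [Fre76], and reduce to Theorem 1.

Sample colors at rate $\min\{1,Cb\log n/T\}$, for a large constant $C$. With high probability, the sample $R$ contains a live color for every pair $(I,J)$ in this case, and $|R\cap C_I|=\tilde O(gb)=\tilde O(g^9)$ for every $I$. For each such pair, store one live color $x_0\in R$.

Let $c_j(x)$ count the occurrences of $x$ in the first $j$ blocks. For every superblock $I$, block $i$ of $I$, and $z\in R\cap C_I$, form the set
$$A_{i,z}=\{(x,\ c_{i-1}(x)-c_{i-1}(z)) : x\in C_I\}.$$
For every superblock $J$, block $j$ of $J$, $z\in R\cap C_J$, and $d\in\{0,\dots,4k\}$, form the set
$$B_{j,z,d}=\{(x,\ c_j(x)-c_j(z)-d) : x\in C_J\}.$$

Since $F_{ij}=c_j-c_{i-1}$, the common elements of $A_{i,x_0}$ and $B_{j,x_0,d}$ correspond exactly to the colors $x\in C_I\cap C_J$ with $F_{ij}(x)=F_{ij}(x_0)+d$. By (5) and the liveness of $x_0$,
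$$F_{ij}(x_0)\le\max_{x\in C_I\cap C_J}F_{ij}(x)\le\mu+2k\le F_{ij}(x_0)+4k .$$
We query all $4k+1$ values of $d$. The common element returned for the largest successful $d$ gives a maximizer.

The sets have total size $\tilde O(m\cdot g^9\cdot k\cdot gT)=\tilde O(ng^{14})$. Let $N\ge n$ be an upper bound of this order. Apply Theorem 1 with query parameter $T'=\lfloor T/g^4\rfloor$ and $G=g^{37}$. Its hypotheses hold, because
$$G^5=g^{185}\le T',\qquad G^{142}=g^{5254}\le n/T^2\le N/T'^2 .$$
The query time is $\tilde O(kT')=\tilde O(T)$, and the space is
$$\tilde O\Big(\frac{n^2g^{28}\cdot g^8}{T^2g^{37}}\Big)=\tilde O\Big(\frac{n^2}{T^2g}\Big).$$
This completes the proof of Theorem 3. ∎
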